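\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\siglow}{\underline{\sigma}}
\newcommand{\sighigh}{\overline{\sigma}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Bezdek's conjecture and the Blaschke-Lebesgue problem]{Bezdek's conjecture and lower bounds for the spherical Blaschke-Lebesgue problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
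We prove that, in every dimension, the spherical orthant is the unique body of least volume among spherical convex bodies of constant width $\pi/2$. This confirms a conjecture of Bezdek. Equivalently, a self-dual cone in $\R^N$ has Gaussian measure at least $2^{-N}$. The proof rests on a monotonicity formula for a convex function and its Legendre transform. Combining it with a transport argument, we improve the asymptotic lower bound of Hall, Prymak and Sujsuntinukul at every width $w\in(0,\pi)$. In Euclidean space, we raise Schramm's asymptotic lower bound for the effective radius of a body of constant width $2$ from $\sqrt3-1=0.732\ldots$ to $0.865$; the known upper bound is $0.891$.
\end{abstract}

\maketitle

\section{Introduction}

How small can the volume of a convex body of given constant width be? This is the Blaschke-Lebesgue problem, and in the plane the answer is given by the Reuleaux triangle. In high dimensions one studies the number $r_n$ for which the least volume of a body of constant width $2$ in $\R^n$ equals $r_n^n\vol_n(\mathbb B^n_E)$, where $\mathbb B^n_E$ is the Euclidean unit ball. Schramm \cite{SchrammVol} showed that $r_n>\sqrt3-1$, and a construction of Arman, Bondarenko, Nazarov, Prymak and Radchenko \cite{ABNPR} gives $r_n<0.891$ for large $n$.

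Hall, Prymak and Sujsuntinukul \cite{HPS} studied the same question on the unit sphere $\Sph^n\subset\R^{n+1}$, and we follow their notation. Write $\mu_n$ for the spherical measure, $\mathbb B^n(r)$ for a geodesic ball of radius $r$, and $\mathcal C_n(w)$ for the family of convex bodies of constant width $w\in(0,\pi)$ in $\Sph^n$. Put
\[
\sigma_n(w):=\inf_{K\in\mathcal C_n(w)}\left(\frac{\mu_n(K)}{\mu_n(\mathbb B^n(w/2))}\right)^{1/n},
\]
and let $\siglow(w)$ and $\sighigh(w)$ be the lower and upper limits of $\sigma_n(w)$ as $n\to\infty$. The main theorem of \cite{HPS} reads
\[
0<\sigma_\ell(w)\le\siglow(w)\le\sighigh(w)\le\sigma_u(w)<1,
\]
with explicit functions $\sigma_\ell$ and $\sigma_u$, which are recalled in Section~\ref{sec:other}.

The central width $w=\pi/2$ has a natural candidate for the minimizer, the orthant $\mathcal O_n:=\Sph^n\cap\R^{n+1}_+$. It is extremal for $n=2$ by the Blaschke-Leichtweiss theorem \cite{Leichtweiss}, and Bezdek \cite[Conjecture~2.17]{Bezdek} conjectured that it is extremal for all $n\ge3$. The orthant covers the fraction $2^{-(n+1)}$ of the sphere. The lower bound for this fraction proved in \cite{HPS} is $(0.4317\ldots+o(1))^n$; as reported there, it had been announced by Nazarov. Our first result settles the conjecture.

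\begin{theorem}\label{thm:central}
For every $n\ge2$ and every $K\in\mathcal C_n(\pi/2)$,
\[
\mu_n(K)\ge 2^{-(n+1)}\mu_n(\Sph^n),
\]
with equality if and only if $K$ is congruent to $\mathcal O_n$. In particular, $\siglow(\pi/2)=\sighigh(\pi/2)=1/\sqrt2$.
\end{theorem}

For the other widths we need two explicit functions. For $0\le\beta<1$ put $B_\beta:=\beta-\log(1-\beta^2)$, and for $0\le s<1$ define $\zeta(s)>0$ by
\begin{equation}\label{eq:zeta}
\zeta(s)^2:=\max\left\{\frac{1+3s^2}{4},\ \sup_{0\le\beta<1}\frac{s}{sB_\beta+\sqrt{s^2B_\beta^2+(1-\beta)^2}}\right\}.
\end{equation}
With $c:=|\cos w|$, let
\[
\sigma_*(w):=\begin{cases}
\displaystyle\sup_{0\le s<\sqrt{c/(1+c)}}\zeta(s)\sqrt{2-\frac{2cs^2}{c-s^2}}&\text{if }0<w<\pi/2,\\[3ex]
\displaystyle\frac{\zeta(\sqrt c)}{\sin(w/2)}&\text{if }\pi/2\le w<\pi.
\end{cases}
\]

\begin{theorem}\label{thm:all}
For each $w\in(0,\pi)$ we have
\[
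\siglow(w)\ge\sigma_*(w)>\sigma_\ell(w).
\]
Moreover, $\sigma_*(w)>1/\sqrt2$ for $w\ne\pi/2$, so $\siglow$ attains its minimum only at $\pi/2$.
\end{theorem}

The method also applies to the Euclidean problem.

\begin{theorem}\label{thm:euclid}
For every $n\ge1$, each body $K\subset\R^n$ of constant width $2$ satisfies
\[
\vol_n(K)\ge\frac{\sqrt\pi}{e}\,(0.865)^n\vol_n(\mathbb B^n_E).
\]
In particular, $\liminf_{n\to\infty}r_n\ge0.865$.
\end{theorem}

Table~\ref{tab} compares the bounds. We do not improve the upper bounds, and the exact asymptotics remain open for $w\ne\pi/2$ and in $\R^n$. Remark~\ref{rem:open} isolates one inequality that would give $\lim_n\sigma_n(w)=\sigma_u(w)$ for all $w$.

\begin{table}[ht]
\centering
\begin{tabular}{l|cccc}
&$\R^n$&$w=\pi/3$&$w=\pi/2$&$w=2\pi/3$\\\hline
lower bound in \cite{SchrammVol,HPS}&$0.732$&$0.666$&$0.610$&$0.942$\\
lower bound proved here&$0.865$&$0.841$&$1/\sqrt2$&$0.980$\\
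upper bound in \cite{ABNPR,HPS}&$0.891$&$0.874$&$1/\sqrt2$&$0.986$
\end{tabular}
\medskip
\caption{Asymptotic bounds for the effective radius. The new entries for $w=\pi/3$ and $w=2\pi/3$ use $(s^2,\beta)=(7/50,2/5)$ and $(1/2,1/8)$.}
\label{tab}
\end{table}

Theorem~\ref{thm:central} is proved in Section~\ref{sec:central}. Let $G(\alpha)$ be the probability that two standard Gaussian vectors with correlation $-\cos\alpha$ both lie in a given self-dual cone in $\R^N$. Using a vector field of constant divergence, we show that $G(\alpha)/\alpha^N$ is non-increasing, and then compare $\alpha=\pi/2$ with $\alpha=\pi$. We carry this out for arbitrary convex functions, since that generality is needed for the other widths. Section~\ref{sec:diameter} gives a Gaussian estimate for sets of bounded diameter, from which Theorems~\ref{thm:all} and~\ref{thm:euclid} are deduced in Section~\ref{sec:other}.

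The use of Gaussian measure and the Moreau decomposition in this problem comes from \cite{HPS}. Interpolation along the path $X\cos\varphi+Y\sin\varphi$ is a device of Maurey and Pisier \cite{Pisier}. In Subsection~\ref{sub:transport} we bound a volume through the Jacobian of a smoothed proximal map and a Hermite expansion. This follows the general strategy of OpenAI's work on the Mahler conjecture \cite{OpenAI}, although no result of that paper is used.

\section{Basic spherical and convex geometry}\label{sec:basic}

Let $\nu_n:=\mu_n/\mu_n(\Sph^n)$. For fixed $0<r<\pi/2$ we have $\nu_n(\mathbb B^n(r))^{1/n}\to\sin r$. The dual of $K\subset\Sph^n$ is $K^*:=\{x\in\Sph^n:\ip xa\ge0\text{ for all }a\in K\}$, and the dual $C^*$ of a cone $C\subset\R^N$ is defined by the same inequalities.

We need only two facts about constant width; see \cite{HW,LassakComplete,LassakSurvey}. If $w\le\pi/2$, then $K\in\mathcal C_n(w)$ has diameter $w$ and is the intersection of the geodesic balls of radius $w$ centered at its points. If $w>\pi/2$, then $K^*\in\mathcal C_n(\pi-w)$ and $K=K^{**}$. Take $A=K$ in the first case and $A=K^*$ in the second, and put $c=|\cos w|$ and $h=\max\{\cos w,0\}$. Then
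\begin{equation}\label{eq:KA}
\ip{a}{a'}\ge c\ \text{ for }a,a'\in A,\qquad K=\{x\in\Sph^n:\ip xa\ge h\text{ for all }a\in A\}.
\end{equation}
Let $\gamma_N$ be the standard Gaussian measure on $\R^N$ and $\phi_N$ its density. By \eqref{eq:KA}, the cone $C$ generated by $K\in\mathcal C_n(\pi/2)$ is self-dual, and $\gamma_{n+1}(C)=\nu_n(K)$ by polar coordinates.

All convex functions $\psi:\R^N\to\R\cup\{+\infty\}$ below are proper and lower semicontinuous. The Legendre transform is $\psi^*(y):=\sup_x(\ip xy-\psi(x))$. Thus $\psi(x)+\psi^*(y)\ge\ip xy$, with equality exactly when $y\in\partial\psi(x)$. The proximal map of $\psi$ sends $x$ to the unique $m$ with $x-m\in\partial\psi(m)$. It is the $1$-Lipschitz gradient of a convex function \cite{Moreau}, so almost everywhere its derivative is a symmetric matrix between $0$ and $I$. The nearest-point projection $\Pi$ onto a closed convex cone $C$ is positively homogeneous and satisfies
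\begin{equation}\label{eq:moreau}
\Pi(x)-x\in C^*,\qquad\ip{\Pi(x)}{\Pi(x)-x}=0,\qquad\nabla\|\Pi(x)\|^2=2\Pi(x).
\end{equation}
We will also use the following consequences of Stirling's formula:
\begin{equation}\label{eq:stirling}
N!\le e\sqrt N\,(N/e)^N,\qquad\vol_N(\mathbb B_E^N)\le(\pi N)^{-1/2}(2\pi e/N)^{N/2}.
\end{equation}

\section{The sharp bound at the central width}\label{sec:central}

\subsection{A monotonicity formula}

Let $X,Y$ be independent standard Gaussian vectors in $\R^N$, and put
\[
Z_\varphi:=X\cos\varphi+Y\sin\varphi,\qquad Z'_\varphi:=-X\sin\varphi+Y\cos\varphi.
\]
For $0<\alpha\le\pi$ and a convex function $\psi$, define
\[
k:=\frac1{1-\cos\alpha},\qquad\ell:=\frac{\pi(1-\cos\alpha)}{2\alpha},
\]
\[
G(\alpha):=\E\exp\Bigl(-k\ell^2\bigl(\psi(Z_0/\ell)+\psi^*(Z_\alpha/\ell)\bigr)\Bigr).
\]
The expectation is finite because $\psi$ and $\psi^*$ have affine minorants.

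\begin{proposition}\label{prop:mono}
The function $G(\alpha)/\alpha^N$ is non-increasing on $(0,\pi]$.
\end{proposition}

The model case is $N=1$, with $\psi=0$ on $\R_+$ and $\psi=+\infty$ elsewhere. Then $G(\alpha)=\alpha/(2\pi)$ is the measure of a planar wedge of angle $\alpha$. The field $\Xi$ below generalizes the one which closes this wedge like a fan.

\begin{proof}
Assume first that $\psi$ is strongly convex and has a Lipschitz gradient. Then so does $\psi^*$, and the differentiations and integrations by parts below are justified by Gaussian decay. We show that $\alpha G'(\alpha)\le NG(\alpha)$.

\emph{Step 1: the derivative of $G$.} Put $f(x):=\ell^2\psi(x/\ell)$, so that $f^*(x)=\ell^2\psi^*(x/\ell)$, and let
\[
P:=\nabla f(Z_0),\quad Q:=\nabla f^*(Z_\alpha),\quad S:=f(Z_0)+f^*(Z_\alpha),\quad\widetilde S:=f^*(P)+f(Q).
\]
Then $G(\alpha)=\E e^{-kS}$ and
\begin{equation}\label{eq:SS}
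S+\widetilde S=\ip P{Z_0}+\ip Q{Z_\alpha}.
\end{equation}
With $\theta:=\alpha\cot(\alpha/2)$, we have $\alpha k'/k=-\theta$ and $\alpha\ell'/\ell=\theta-1$. Also, \eqref{eq:SS} gives $\ell\,\partial S/\partial\ell=2S-(S+\widetilde S)=S-\widetilde S$. Therefore
\begin{equation}\label{eq:Gprime}
\alpha G'(\alpha)=\E\bigl[\mathcal D\,e^{-kS}\bigr],\qquad
\mathcal D:=k\bigl(S+(\theta-1)\widetilde S-\alpha\ip Q{Z'_\alpha}\bigr).
\end{equation}

\emph{Step 2: the vector field.} Fix $\alpha$ and regard $(X,Y)$ as a point of $\R^{2N}$. For $0\le\varphi\le\alpha$ put
\[
a_\varphi:=k(1-\cos(\alpha-\varphi)),\qquad b_\varphi:=k(1-\cos\varphi).
\]
Note that $(a_0,b_0)=(1,0)$, $(a_\alpha,b_\alpha)=(0,1)$, and
\begin{equation}\label{eq:weights}
2\int_0^\alpha a_\varphi\sin\varphi\,d\varphi=2\int_0^\alpha b_\varphi\sin(\alpha-\varphi)\,d\varphi=2-k\alpha\sin\alpha=2-\theta.
\end{equation}
Define $U_\varphi$, $V_\varphi$ and $u_\varphi$ by
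\[
Z_\varphi=a_\varphi U_\varphi+b_\varphi V_\varphi,\qquad V_\varphi=\nabla f(U_\varphi),\qquad u_\varphi:=a_\varphi U_\varphi.
\]
The maps $a_\varphi\,\mathrm{id}+b_\varphi\nabla f$ are strongly monotone, uniformly in $\varphi$. Hence $U_\varphi$ and $V_\varphi$ are well-defined, uniformly Lipschitz functions of $Z_\varphi$, and for fixed $(X,Y)$ they are Lipschitz in $\varphi$. Consider the Lipschitz vector field
\[
\Xi(X,Y):=\left(-X+2\int_0^\alpha u_\varphi\sin\varphi\,d\varphi,\ -2\int_0^\alpha u_\varphi\cos\varphi\,d\varphi\right).
\]
For any Lipschitz map $u$, the field $(u(Z_\varphi)\sin\varphi,-u(Z_\varphi)\cos\varphi)$ has divergence zero by the chain rule. Thus $\operatorname{div}\Xi=-N$. Writing $\partial_\Xi$ for the derivative along $\Xi$ and integrating by parts, we get
\begin{equation}\label{eq:stein}
NG(\alpha)=\E\Bigl[\bigl(-\ip{\Xi}{(X,Y)}-k\,\partial_\Xi S\bigr)e^{-kS}\Bigr].
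\end{equation}
By \eqref{eq:Gprime}, it suffices to prove the pointwise inequality
\begin{equation}\label{eq:pointwise}
-\ip{\Xi}{(X,Y)}-k\,\partial_\Xi S\ge\mathcal D.
\end{equation}

\emph{Step 3: proof of \eqref{eq:pointwise}.} We omit the subscript $\varphi$, and primes now denote derivatives in $\varphi$. Since $\nabla f^*(V)=U$, $u'+bV'=Z'-b'V$ and $\ip UV=f(U)+f^*(V)$, for almost every $\varphi$ we have
\begin{align*}
\left(\tfrac12\|u\|^2+ab\,f^*(V)\right)'&=\ip u{u'+bV'}+(ab)'f^*(V)\\
&=\ip u{Z'}-ab'f(U)+a'b\,f^*(V).
\end{align*}
The function being differentiated equals $\|X\|^2/2$ at $\varphi=0$ and vanishes at $\varphi=\alpha$. Moreover, $b'=k\sin\varphi$ and $a'=-k\sin(\alpha-\varphi)$. Consequently,
\begin{equation}\label{eq:energy}
\begin{split}
-\ip\Xi{(X,Y)}&=\|X\|^2+2\int_0^\alpha\ip u{Z'}\,d\varphi\\
&=2k\int_0^\alpha\bigl(a\sin\varphi\,f(U)+b\sin(\alpha-\varphi)f^*(V)\bigr)\,d\varphi.
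\end{split}
\end{equation}
Next,
\begin{align*}
\partial_\Xi Z_0&=-Z_0+2\int_0^\alpha aU\sin\varphi\,d\varphi,\\
\partial_\Xi Z_\alpha&=-Z_0\cos\alpha-2\int_0^\alpha(Z_\varphi-bV)\sin(\alpha-\varphi)\,d\varphi\\
&=-Z_\alpha+\alpha Z'_\alpha+2\int_0^\alpha bV\sin(\alpha-\varphi)\,d\varphi,
\end{align*}
where the last line follows on substituting $Z_\varphi=Z_\alpha\cos(\alpha-\varphi)-Z'_\alpha\sin(\alpha-\varphi)$, also for $\varphi=0$. Now $\partial_\Xi S=\ip P{\partial_\Xi Z_0}+\ip Q{\partial_\Xi Z_\alpha}$. By \eqref{eq:SS} and \eqref{eq:energy}, the left-hand side of \eqref{eq:pointwise} equals
\begin{align*}
k\bigl(S+\widetilde S-\alpha\ip Q{Z'_\alpha}\bigr)&+2k\int_0^\alpha a\sin\varphi\,\bigl(f(U)-\ip PU\bigr)\,d\varphi\\
&+2k\int_0^\alpha b\sin(\alpha-\varphi)\bigl(f^*(V)-\ip QV\bigr)\,d\varphi.
\end{align*}
We have $f(U)-\ip PU\ge-f^*(P)$ and $f^*(V)-\ip QV\ge-f(Q)$, and the weights are non-negative. By \eqref{eq:weights}, the two integral terms add up to at least $-k(2-\theta)\widetilde S$. This proves \eqref{eq:pointwise}.

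\emph{Step 4: general $\psi$.} Let $e_\varepsilon\psi(x):=\inf_y(\psi(y)+\|x-y\|^2/(2\varepsilon))$ be the Moreau envelope, and put $q(x):=\|x\|^2/2$. The function $\psi_\varepsilon:=e_\varepsilon\psi+\varepsilon q$ is strongly convex with a Lipschitz gradient, and $\psi_\varepsilon^*=e_\varepsilon(\psi^*+\varepsilon q)$. Hence
\[
e_\varepsilon\psi\le\psi_\varepsilon\le\psi+\varepsilon q,\qquad e_\varepsilon(\psi^*)\le\psi_\varepsilon^*\le\psi^*+\varepsilon q.
\]
So $\psi_\varepsilon\to\psi$ and $\psi_\varepsilon^*\to\psi^*$ pointwise as $\varepsilon\to0$, and each family has a common affine minorant for $\varepsilon\le1$. The monotonicity passes to the limit by dominated convergence.
\end{proof}

We have $(k,\ell)=(1,1)$ at $\alpha=\pi/2$ and $(k,\ell)=(1/2,1)$ at $\alpha=\pi$. Thus the inequality $G(\pi/2)\ge2^{-N}G(\pi)$ takes the following form.

\begin{theorem}\label{thm:functional}
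For every convex function $\psi$ on $\R^N$,
\[
\int e^{-\psi}\,d\gamma_N\int e^{-\psi^*}\,d\gamma_N\ge2^{-N}\int e^{-(\psi(x)+\psi^*(-x))/2}\,d\gamma_N(x).
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:central}}

Let $C\subset\R^N$ be a closed convex cone, and let $\psi$ be $0$ on $C$ and $+\infty$ elsewhere. Then $\psi^*$ is $0$ on $-C^*$ and $+\infty$ elsewhere, so Theorem~\ref{thm:functional} gives
\[
\gamma_N(C)\,\gamma_N(C^*)\ge2^{-N}\gamma_N(C\cap C^*).
\]
A self-dual cone has non-empty interior, and therefore satisfies $\gamma_N(C)\ge2^{-N}$. With $N=n+1$, this is the inequality in Theorem~\ref{thm:central}. The orthant attains it, so $\sigma_n(\pi/2)\to1/(2\sin(\pi/4))=1/\sqrt2$. It remains to treat the equality case.

\begin{proposition}
If $C=C^*\subset\R^N$ and $\gamma_N(C)=2^{-N}$, then $C$ is an orthogonal image of $\R_+^N$.
\end{proposition}

\begin{proof}
We use induction on $N$; the case $N=1$ is clear. Here $G(\alpha)$ is the probability that $Z_0$ and $-Z_\alpha$ both lie in $C$. Since $G(\pi/2)=4^{-N}$ and $G(\pi)=2^{-N}$, Proposition~\ref{prop:mono} forces $G(\alpha)=(\alpha/2\pi)^N$ on $[\pi/2,\pi]$. At $\alpha=\pi/2$, the $\alpha$-derivative of the joint density of $(Z_0,-Z_\alpha)$ at the point $(p,q)$ is $\ip pq\phi_N(p)\phi_N(q)$. So $m:=\int_Cx\,d\gamma_N(x)$ satisfies
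\begin{equation}\label{eq:bary}
\|m\|^2=G'(\pi/2)=\frac{2N}{\pi}\,4^{-N}.
\end{equation}

Let $\Pi$ be the projection onto $C$. For $p,q\in C$ put $u_\varphi:=\Pi(p\cos\varphi-q\sin\varphi)$ and
\[
\Xi_1:=-p+2\int_0^{\pi/2}u_\varphi\sin\varphi\,d\varphi,\qquad\Xi_2:=2\int_0^{\pi/2}u_\varphi\cos\varphi\,d\varphi.
\]
As before, $(\Xi_1,\Xi_2)$ is a Lipschitz field of divergence $-N$. By \eqref{eq:moreau},
\[
\ip{\Xi_1}p+\ip{\Xi_2}q=-\|p\|^2+\|u_0\|^2-\|u_{\pi/2}\|^2=0,
\]
because $u_0=p$ and $u_{\pi/2}=\Pi(-q)=0$. Let $\eta$ be the inner unit normal of $C$, which is unique almost everywhere on $\partial C$, and let $\gamma_\partial$ be the surface measure on $\partial C$ weighted by $\phi_N$. The divergence theorem on $C\times C$ gives
\begin{equation}\label{eq:flux}
\begin{split}
N4^{-N}={}&\int_{\partial C}\int_C\ip{\eta(p)}{\Xi_1}\,d\gamma_N(q)\,d\gamma_\partial(p)\\
&+\int_{\partial C}\int_C\ip{\eta(q)}{\Xi_2}\,d\gamma_N(p)\,d\gamma_\partial(q).
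\end{split}
\end{equation}
For $q\in\partial C$ we have $\eta(q)\in C^*=C$ and $\ip{\eta(q)}q=0$. Hence \eqref{eq:moreau} yields $\ip{\eta(q)}{u_\varphi}\ge\ip{\eta(q)}p\cos\varphi$, and so $\ip{\eta(q)}{\Xi_2}\ge\frac\pi2\ip{\eta(q)}p$. Since $\int_{\partial C}\eta\,d\gamma_\partial=m$, the second term in \eqref{eq:flux} is at least $\frac\pi2\|m\|^2$, which equals $N4^{-N}$ by \eqref{eq:bary}.

The integrand of the first term is $2\int_0^{\pi/2}\ip{\eta(p)}{u_\varphi}\sin\varphi\,d\varphi$, and $\ip{\eta(p)}{u_\varphi}\ge0$. It must therefore vanish almost everywhere. By continuity and homogeneity of $\Pi$, there is a point $p\in\partial C$ with a unique inner unit normal $\eta$ such that
\[
\ip\eta{\Pi(\lambda p-q)}=0\qquad\text{for all }\lambda>0\text{ and }q\in C.
\]
If $\ip x\eta<0$, then uniqueness of the normal gives $p-x/\lambda\in C$ for large $\lambda$. Taking $q=\lambda p-x$, we get $\Pi(x)\in\eta^\perp$. By continuity, $\Pi$ maps $\eta^\perp$ into itself.

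Now let $y\in C$ and $x:=y-\ip y\eta\eta$. Then $v:=\Pi(x)-x$ lies in $C^*\cap\eta^\perp$, so
\[
0\le\ip yv=\ip xv=-\|v\|^2.
\]
Thus $x\in C$. Since $\eta\in C=C^*$, it follows that $C=C'+\R_+\eta$ with $C':=C\cap\eta^\perp$. The cone $C'$ is self-dual in $\eta^\perp$ and has Gaussian measure $2^{-(N-1)}$ there, so the induction hypothesis applies.
\end{proof}

\section{Gaussian bounds for sets of bounded diameter}\label{sec:diameter}

In this section $A\subset\R^N$ is a non-empty compact set of Euclidean diameter at most $d$, and
\[
F(x):=\max_{a\in A}\|x-a\|.
\]
The function $F$ is convex and $1$-Lipschitz. Hence, for $0<s<1$,
\begin{equation}\label{eq:split}
F(x+y)^2\le\frac{F(x)^2}{1-s^2}+\frac{\|y\|^2}{s^2}.
\end{equation}
All our remaining results come from the following estimate.

\begin{proposition}\label{prop:laplace}
For all $0\le s<1$ and $t>0$,
\begin{equation}\label{eq:laplace}
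\int_{\R^N}e^{-F(x)^2/(2t^2)}\,dx\ge(2\pi t^2)^{N/2}\,\zeta(s)^N\exp\left(-\frac{d^2}{4t^2(1-s^2)}\right).
\end{equation}
\end{proposition}

After rescaling $A$, it is enough to take $t=1$. We treat the two terms in \eqref{eq:zeta} separately. Both arguments use the convex functions
\[
\psi(x):=\frac{F(x)^2-\|x\|^2}2-\frac{d^2}4=\max_{a\in A}\left(\frac{\|a\|^2}2-\ip xa\right)-\frac{d^2}4,\qquad\chi(x):=\psi^*(-x).
\]

\begin{lemma}\label{lem:order}
We have $\psi\le\chi$.
\end{lemma}

\begin{proof}
Let $g(a):=d^2/4-\|a\|^2/2$ on $A$ and $g:=+\infty$ elsewhere. Then $\psi(x)=g^*(-x)$, so $\chi=g^{**}$ is the largest lower semicontinuous convex minorant of $g$. Since $F\le d$ on $A$, the function $\psi$ is one such minorant.
\end{proof}

\subsection{The bound from the monotonicity formula}

First let $s=0$. Replacing $A$ by its closed $\varepsilon$-neighborhood and letting $\varepsilon\to0$ at the end, we may assume that $A$ has interior points. Then $0<\int e^{-\chi}\,d\gamma_N<\infty$. Theorem~\ref{thm:functional} and Lemma~\ref{lem:order} give
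\[
\int e^{-\psi}\,d\gamma_N\int e^{-\chi}\,d\gamma_N\ge2^{-N}\int e^{-\chi}\,d\gamma_N.
\]
So $\int e^{-\psi}\,d\gamma_N\ge2^{-N}$, which is \eqref{eq:laplace} for $s=0$.

For $0<s<1$, put $z^2:=(1+3s^2)/4$ and $\lambda:=(1-s^2)/(4z^2)$, so that $1-\lambda=s^2/z^2$. Let
\[
f_1(x):=\exp\left(-\frac{F(\lambda x)^2}{2\lambda(1-s^2)}\right),\qquad f_2(y):=\exp\left(-\frac{(1-\lambda)\|y\|^2}{2s^2}\right).
\]
By \eqref{eq:split}, $e^{-F(\lambda x+(1-\lambda)y)^2/2}\ge f_1(x)^\lambda f_2(y)^{1-\lambda}$. We have $\int f_2=(2\pi z^2)^{N/2}$, and the case already proved, with $t^2=\lambda(1-s^2)$, gives
\[
\int f_1\ge(2\pi z^2)^{N/2}\exp\left(-\frac{d^2}{4\lambda(1-s^2)}\right).
\]
The Pr\'ekopa-Leindler inequality $\int e^{-F^2/2}\ge(\int f_1)^\lambda(\int f_2)^{1-\lambda}$ now gives \eqref{eq:laplace} with $z$ in place of $\zeta(s)$.

\subsection{The bound from a transport map}\label{sub:transport}

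The next construction is an instance of the proximal average \cite{BGLW,Moreau}.

\begin{lemma}\label{lem:even}
For every $r>0$ there is an even Lipschitz map $y:\R^N\to\R^N$, whose derivative is almost everywhere a symmetric matrix between $-I$ and $I$, such that
\[
F\bigl(r(y(x)+x)\bigr)^2+F\bigl(r(y(x)-x)\bigr)^2\le d^2+4r^2\|x\|^2\qquad\text{for all }x.
\]
\end{lemma}

\begin{proof}
Let $m$ be the proximal map of $\chi$. Since $x-m(x)\in\partial\chi(m(x))$ and $\chi^*(v)=\psi(-v)$, Lemma~\ref{lem:order} gives
\[
\psi(m(x))+\psi(m(x)-x)\le\chi(m(x))+\chi^*(x-m(x))=\ip{m(x)}{x-m(x)}.
\]
Equivalently,
\begin{equation}\label{eq:prox}
F(m(x))^2+F(m(x)-x)^2\le d^2+\|x\|^2.
\end{equation}
Put $y(x):=(m(2rx)+m(-2rx))/(2r)$. This map is even, and its derivative $Dm(2rx)-Dm(-2rx)$ has the required form. The point $r(y(x)+x)$ is the midpoint of $m(2rx)$ and $m(-2rx)+2rx$, while $r(y(x)-x)$ is the midpoint of $m(2rx)-2rx$ and $m(-2rx)$. Now use the convexity of $F^2$ and apply \eqref{eq:prox} at $\pm2rx$.
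\end{proof}

\begin{proof}[Completion of the proof of Proposition~\ref{prop:laplace}]
Fix $0<s<1$ and $0\le\beta<1$. Put $L:=-\log(1-\beta^2)$, and let $z>0$ be such that $z^2$ is the corresponding fraction in \eqref{eq:zeta}. We must prove \eqref{eq:laplace} with $z$ in place of $\zeta(s)$. Since $s^2\le(1+3s^2)/4$, we may assume that $z>s$.

The number $z$ solves $(1-\beta)^2z^4+2s^2(\beta+L)z^2=s^2$, which can be rewritten as
\begin{equation}\label{eq:zid}
s^2(1+s^2-2z^2)=\bigl((1-\beta)z^2-s^2\bigr)^2+2s^2z^2L.
\end{equation}
The right-hand side is positive, so $2z^2<1+s^2$. We may therefore define
\[
\rho:=\sqrt{\frac{z^2-s^2}{1-z^2}}\in(0,1),\qquad\kappa:=\frac{z^2-s^2}z,\qquad r:=\frac\kappa\rho.
\]
Take $y$ from Lemma~\ref{lem:even}. All expectations below are with respect to $\gamma_N$.

Let $\mathcal N_\rho g(x):=\int g(\rho x+\sqrt{1-\rho^2}\,x')\,d\gamma_N(x')$ be the Ornstein-Uhlenbeck operator. It multiplies the Hermite component of degree $j$ by $\rho^j$. Since $y$ is even, its Hermite expansion has the form $y=y_0+y_2+y_4+\cdots$. The matrix field $M:=\mathcal N_\rho(Dy)$ is odd, symmetric, and lies between $-I$ and $I$. Also $D(\mathcal N_\rho y)=\rho M$, so
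\[
J:=\E\tr M^2=\sum_{j\ge2}j\rho^{2j-2}\,\E\|y_j\|^2.
\]
For even $j\ge2$ we have $1-\rho^{2j}=(1-\rho^4)(1+\rho^4+\dots+\rho^{2j-4})\ge(1-\rho^4)\frac j2\rho^{2j-4}$. Thus
\begin{equation}\label{eq:hermite}
\sum_{j\ge2}\rho^{2j-2}\,\E\|y_j\|^2\le\frac J2,\qquad\sum_{j\ge2}(1-\rho^{2j})\,\E\|y_j\|^2\ge\frac{1-\rho^4}{2\rho^2}J.
\end{equation}

Put $v(x):=r(y(x)+x)$ and $v_\rho:=\mathcal N_\rho v=r\mathcal N_\rho y+\kappa x$. By Lemma~\ref{lem:even} and the evenness of $y$, we have $\E F(v)^2\le d^2/2+2r^2N$. The function $F^2-\|\cdot\|^2$ is convex, so Jensen's inequality and \eqref{eq:hermite} give
\begin{equation}\label{eq:Fv}
\begin{split}
\E F(v_\rho)^2&\le\E F(v)^2-\bigl(\E\|v\|^2-\E\|v_\rho\|^2\bigr)\\
&\le\frac{d^2}2+r^2(1+\rho^2)N-r^2\,\frac{1-\rho^4}{2\rho^2}J\\
&=\frac{d^2}2+(1-s^2)\left(\frac{z^2-s^2}{z^2}N-\frac{1+s^2-2z^2}{2z^2}J\right).
\end{split}
\end{equation}
Our transport map is
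\[
T(x):=zx+\frac{\beta z}\rho\bigl(\mathcal N_\rho y(x)-y_0\bigr)+ry_0.
\]
We have $T-v_\rho=(z-\kappa)x+\rho^{-1}(\beta z-\kappa)(\mathcal N_\rho y-y_0)$, and the two summands are orthogonal in $L^2(\gamma_N)$. By \eqref{eq:hermite},
\[
\E\|T-v_\rho\|^2\le\frac{s^4}{z^2}N+\frac{((1-\beta)z^2-s^2)^2}{2z^2}J.
\]
Combining this with \eqref{eq:split}, \eqref{eq:zid} and \eqref{eq:Fv}, we obtain
\begin{equation}\label{eq:FT}
\E F(T)^2\le\frac{d^2}{2(1-s^2)}+N-LJ.
\end{equation}

On the other hand, $T$ is smooth and $DT=z(I+\beta M)\ge z(1-\beta)I$, so $T$ is a diffeomorphism of $\R^N$. By concavity, $\log(1-\beta^2u)\ge-Lu$ for $0\le u\le1$. As $M$ is odd, it follows that
\begin{equation}\label{eq:det}
\E\log\det DT=N\log z+\tfrac12\,\E\log\det(I-\beta^2M^2)\ge N\log z-\tfrac12LJ.
\end{equation}
Finally, change variables by $T$ and apply Jensen's inequality, \eqref{eq:FT} and \eqref{eq:det}:
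\begin{align*}
\log\int e^{-F^2/2}\,dx&\ge\E\left[-\tfrac12F(T)^2+\log\det DT-\log\phi_N\right]\\
&\ge\frac N2\log(2\pi z^2)-\frac{d^2}{4(1-s^2)}.
\end{align*}
The terms with $J$ have cancelled, and this is the required estimate.
\end{proof}

\section{Lower bounds away from the central width}\label{sec:other}

\subsection{Passing to the sphere}

We convert \eqref{eq:laplace} into a volume bound by means of the Brunn-Minkowski inequality.

\begin{proposition}\label{prop:sphere}
Let $0<c<1$, $0\le s\le\sqrt c$ and $c':=(c-s^2)/(1-s^2)$. Let $0\le\tau<1$ and $h:=\sqrt{\tau c'}$. If $A\subset\Sph^n$ is non-empty and compact, and $\ip a{a'}\ge c$ for all $a,a'\in A$, then
\[
\nu_n\bigl(\{x\in\Sph^n:\ip xa\ge h\text{ for all }a\in A\}\bigr)^{1/n}\ge\zeta(s)\sqrt{1-\tau}-o(1)
\]
as $n\to\infty$, uniformly in $A$.
\end{proposition}

\begin{proof}
Let $\nu$ be the measure in question, and put $N:=n+1$, $\Omega:=\vol_N(\mathbb B_E^N)$ and $H(x):=\min_{a\in A}\ip xa$. For $\lambda>0$, the set $\lambda A$ has $F(x)^2=\|x\|^2+\lambda^2-2\lambda H(x)$, and its squared diameter is at most $2\lambda^2(1-c)$. So Proposition~\ref{prop:laplace} gives
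\begin{equation}\label{eq:Ilow}
\mathcal I(\lambda):=\int_{\R^N}e^{\lambda H(x)-\|x\|^2/2}\,dx\ge(2\pi)^{N/2}\zeta(s)^Ne^{c'\lambda^2/2}.
\end{equation}

We next bound $\mathcal I(\lambda)$ from above. Let $W(R,t):=\vol_N\{x:\|x\|\le R,\ H(x)\ge t\}$. Since $h\ge0$ and $H$ is homogeneous, $W(1,h)\le\nu\Omega$. Since $H$ is concave, the Brunn-Minkowski inequality shows that $W(1,t)^{1/N}$ is concave on the interval where it is positive.

The number $h$ is interior to this interval. Indeed, the point $m$ of the convex hull of $A$ nearest to the origin satisfies $H(m/\|m\|)\ge\|m\|\ge\sqrt c>h$. Also $W(1,h)<\Omega=W(1,-1)$, so a supporting line at $h$ has negative slope. By homogeneity, there is $\mu>0$ such that
\[
W(R,t)\le\nu\Omega\,\bigl((1+\mu h)R-\mu t\bigr)_+^N\qquad\text{for all }R>0,\ t\in\R.
\]

Fix $\varepsilon>0$ with $\delta:=(1+\varepsilon)^{-1}-\tau>0$. Put $b:=\sqrt{N\delta}$ and choose $\lambda:=\mu b$. By Fubini's theorem,
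\begin{align*}
\mathcal I(\lambda)&=\int_0^\infty Re^{-R^2/2}\int_{\R}\lambda e^{\lambda t}\,W(R,t)\,dt\,dR\\
&\le\nu\Omega\,N!\,b^{-N}\int_0^\infty Re^{-R^2/2+b(1+\mu h)R}\,dR\\
&\le C_\varepsilon\,\nu\Omega\,N!\,b^{-N}e^{(1+\varepsilon)b^2(1+\mu h)^2/2}.
\end{align*}
Here $C_\varepsilon$ depends only on $\varepsilon$; we used that $Re^{-R^2/2}$ is at most a constant multiple of $e^{-R^2/(2+2\varepsilon)}$. By Cauchy--Schwarz,
\[
(1+\mu h)^2\le(\delta+\tau)(\delta^{-1}+c'\mu^2)=\frac{\delta^{-1}+c'\mu^2}{1+\varepsilon},
\]
so the last exponent is at most $(N+c'\lambda^2)/2$. Comparing with \eqref{eq:Ilow} and using \eqref{eq:stirling}, we find
\[
\nu\ge\frac{(2\pi N\delta/e)^{N/2}\,\zeta(s)^N}{C_\varepsilon\,\Omega\,N!}\ge\frac{\sqrt\pi}{eC_\varepsilon}\bigl(\zeta(s)\sqrt\delta\bigr)^N.
\]
Take $n$th roots, let $n\to\infty$, and then let $\varepsilon\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:all}}

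Let $c=|\cos w|$ and represent $K\in\mathcal C_n(w)$ by \eqref{eq:KA}. For $w>\pi/2$, apply Proposition~\ref{prop:sphere} with $s=\sqrt c$ and $\tau=0$. For $w<\pi/2$, apply it with $s^2<c/(1+c)$ and $\tau=c^2/c'$, so that $h=c$ and
\[
1-\tau=(1-c)\left(1-\frac{cs^2}{c-s^2}\right)=\sin^2(w/2)\left(2-\frac{2cs^2}{c-s^2}\right)>0.
\]
In both cases, division by $\sin(w/2)$ gives $\siglow(w)\ge\sigma_*(w)$. The case $w=\pi/2$ follows from Theorem~\ref{thm:central}.

For the remaining assertions we use only that $\zeta(s)^2\ge(1+3s^2)/4$ and $\zeta(s)^2\ge s$, the latter being the choice $\beta=0$ in \eqref{eq:zeta}. Recall from \cite{HPS} that $\sigma_\ell=\max\{\sigma_\ell^{\mathrm{Sch}},\sigma_\ell^{\mathrm G}\}$, where the two terms are as given below.

\emph{Case 1: $w>\pi/2$.} Here $\sigma_*(w)^2\ge(1+3c)/(2+2c)>1/2$. With $t=(w-\pi/2)/2$ and $\xi_*=0.4317\ldots$, the bounds of \cite{HPS} are
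\[
\sigma_\ell^{\mathrm{Sch}}(w)\sin\frac w2=\sqrt{\frac{2c}{1+c}},\qquad\sigma_\ell^{\mathrm G}(w)\sin\frac w2=\sin(\sin^{-1}\xi_*+t).
\]
Both quantities are less than $\zeta(\sqrt c)$. Indeed, $2c/(1+c)<\sqrt c$. For the second one, $\sin^{-1}\xi_*<\pi/6$ and $\sin2t=c$, while
\[
\sin^2\left(\frac\pi6+t\right)=\frac{2-\sqrt{1-c^2}+\sqrt3\,c}4\le\frac{1+(1+\sqrt3)c}4<\frac{1+3c}4.
\]

\emph{Case 2: $w\le\pi/2$.} For $w<\pi/2$ and small $s>0$,
\[
\sigma_*(w)^2\ge\tfrac12(1+3s^2)\bigl(1-s^2+O(s^4)\bigr)>\tfrac12.
\]
Next, $\sigma_\ell^{\mathrm{Sch}}(w)=2\sqrt c/(\sqrt c+\sqrt{1+2c})$. This is at most $2/3<1/\sqrt2$ if $c\le1/2$, and it is always less than $\sqrt3-1$. If $c\ge1/2$, the choice $s=2/5$ gives $\sigma_*(w)^2\ge52/85>(\sqrt3-1)^2$.

Finally, $\sigma_\ell^{\mathrm G}(w)=\xi/\sin(w/2)$, where $\xi$ is the smallest positive root of
\[
(1-D\xi)^2=R^2\xi^2(1-\xi^2),\qquad R=1+2\cot w,\quad D=\sqrt{1+R^2}.
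\]
By the intermediate value theorem, the equation $u(D+R\sqrt{1-u^2})=1$ has a solution $u\in(0,1/2)$, and this solution is a root of the quartic. Since $D\ge(1+R)/\sqrt2$, we get
\[
\xi^{-1}\ge D+\frac{\sqrt3}2R>2+3\cot w.
\]
Put $x=\sin(w/2)\in(0,1/\sqrt2]$. Then $x\cot w\ge(1-2x^2)/2$, so $x/\xi>2x+\frac32-3x^2\ge\sqrt2$. Thus $\sigma_\ell^{\mathrm G}(w)<1/\sqrt2\le\sigma_*(w)$, which completes the proof.\qed

\begin{remark}\label{rem:open}
We do not know whether \eqref{eq:laplace} holds with $(1+s)/2$ in place of $\zeta(s)$; the two agree at $s=0$. If it does, the proof above gives $\lim_n\sigma_n(w)=\sigma_u(w)$ for every $w$. For $w\ge\pi/2$ this is immediate from the formula $\sigma_u(w)=(1+\sqrt c)/(2\sin(w/2))$ in \cite{HPS}. For $w<\pi/2$, the value $\sigma_u(w)$ is the maximum of $\frac12(x^{2/3}+y^{2/3})^{3/2}$ on the arc $x^2=2-2\sqrt2\,y-y^2/c$, $x,y\ge0$. At the maximum point put $s=(y/x)^{2/3}$. Stationarity gives $y/s^2=\sqrt2+y/c$, whence
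\[
\sigma_u(w)=\frac{1+s}2\sqrt{x^2+\frac{y^2}{s^2}}=\frac{1+s}2\sqrt{2-\frac{2cs^2}{c-s^2}}.
\]
\end{remark}

\subsection{The Euclidean case}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Take $A=K$, $N=n$ and $d=2$ in Section~\ref{sec:diameter}. Since $K$ has constant width $2$, we have $K=\{F\le2\}$, and $F<2$ in the interior of $K$. By the Brunn-Minkowski inequality, $\vol_n\{F\le R\}^{1/n}$ is concave in $R$ where it is positive. It is also unbounded, so there is $\mu>0$ with
\[
\vol_n\{F\le R\}\le\vol_n(K)\bigl(1+\mu(R-2)\bigr)_+^n\qquad\text{for all }R\in\R.
\]
Choose $t^2=2/(n\mu)$. Since $F^2\ge4+4(F-2)$,
\begin{align*}
e^{2/t^2}\int e^{-F^2/(2t^2)}\,dx&\le\int e^{-n\mu(F-2)}\,dx\\
&\le\vol_n(K)\int_{-n}^\infty e^{-u}\left(1+\frac un\right)^ndu=\frac{n!\,e^n}{n^n}\vol_n(K).
\end{align*}
Let $s^2<1/2$ and $\delta:=(1-2s^2)/(1-s^2)$. For every $t>0$ we have $t^ne^{\delta/t^2}\ge(2e\delta/n)^{n/2}$. Hence Proposition~\ref{prop:laplace} and \eqref{eq:stirling} give
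\[
\vol_n(K)\ge\frac{(2\pi t^2)^{n/2}\zeta(s)^ne^{\delta/t^2}}{e\sqrt n}\ge\frac{\sqrt\pi}e\bigl(\zeta(s)\sqrt{2\delta}\bigr)^n\vol_n(\mathbb B_E^n).
\]
Take $s^2=3/16$ and $\beta=1/3$. Then $2\delta=20/13$ and $B_\beta=\frac13+\log\frac98<0.4512$, so
\[
\zeta(s)^{-2}\le B_\beta+\sqrt{B_\beta^2+64/27}<2.056.
\]
It remains to note that $20/(13\cdot2.056)>0.74827>0.865^2$.
\end{proof}

As observed in \cite{HPS}, progress at the width $2\pi/3$ bears on Borsuk's problem through Schramm's illumination argument \cite{SchrammIll}, which originally gave the base $\sqrt{3/2}=1.224\ldots$. We record what Proposition~\ref{prop:sphere} yields. The bibliography of \cite{ABPR} lists two recent notes whose titles announce improved upper bounds for Borsuk's problem. We have not seen them, and we claim no priority for the corollary.

\begin{corollary}
For all sufficiently large $n$, every set of diameter $1$ in $\R^n$ can be covered by at most $1.178^n$ sets of smaller diameter.
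\end{corollary}

\begin{proof}
We follow \cite{SchrammIll}. Enlarge the set to a body $K$ of constant width $1$. Given $0<\varepsilon<1$, cover $\partial K$ by at most $(5/\varepsilon)^n$ non-empty compact sets $E_i\subset\partial K$ of diameter at most $\varepsilon$. Let $A_i$ be the set of outer unit normals of $K$ at points of $E_i$. If $a$ is such a normal at $x$, then $x-a\in K$. So $A_i$ has Euclidean diameter at most $1+\varepsilon$, and inner products in $A_i$ are at least $c:=1-(1+\varepsilon)^2/2$.

The choice $\beta=1/8$ gives $\zeta(s)^{-1}<1.1774$ for $s^2$ close to $1/2$. Fix a sufficiently small $\varepsilon$ and apply Proposition~\ref{prop:sphere} with $s=\sqrt c$ and $\tau=0$. For large $n$, the interior of each $A_i^*$ has normalized measure at least $1.1775^{-n}$. By a random choice and the union bound, there are $O(n)\cdot1.1775^n$ unit vectors $u_j$ such that each of these interiors contains some $u_j$.

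Let $K_j$ be the union of those $E_i$ for which $u_j$ is interior to $A_i^*$. If $x,x'\in K_j$ were at distance $1$, then $x-x'$ and $x'-x$ would be outer normals at $x$ and $x'$. Both would have positive inner product with $u_j$, which is impossible. So the compact sets $K_j$ have diameter less than $1$. Their convex hulls with a fixed interior point of $K$ also have diameter less than $1$, and they cover $K$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABNPR} A.~Arman, A.~Bondarenko, F.~Nazarov, A.~Prymak and D.~Radchenko, \emph{Small volume bodies of constant width}, Int. Math. Res. Not. IMRN (2025).

\bibitem{ABPR} A.~Arman, A.~Bondarenko, A.~Prymak and D.~Radchenko, \emph{Borsuk number in four dimensions is at most seven}, arXiv:2610.39078.

\bibitem{BGLW} H.~H.~Bauschke, R.~Goebel, Y.~Lucet and X.~Wang, \emph{The proximal average: basic theory}, SIAM J. Optim. \textbf{19} (2008), 766--785.

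\bibitem{Bezdek} K.~Bezdek, \emph{A new look at the Blaschke-Leichtweiss theorem}, arXiv:2101.00538.

\bibitem{HPS} A.~Hall, A.~Prymak and C.~Sujsuntinukul, \emph{Exponential bounds for the spherical Blaschke-Lebesgue problem}, arXiv:2606.30960.

\bibitem{HW} H.~Han and D.~Wu, \emph{Constant diameter and constant width of spherical convex bodies}, Aequationes Math. \textbf{95} (2021), 167--174.

\bibitem{LassakComplete} M.~Lassak, \emph{Complete spherical convex bodies}, J. Geom. \textbf{111} (2020), Paper No.~35.

\bibitem{LassakSurvey} M.~Lassak, \emph{Spherical geometry---a survey on width and thickness of convex bodies}, in: Surveys in Geometry I, Springer, 2022.

\bibitem{Leichtweiss} K.~Leichtweiss, \emph{Curves of constant width in the non-Euclidean geometry}, Abh. Math. Sem. Univ. Hamburg \textbf{75} (2005), 257--284.

\bibitem{Moreau} J.-J.~Moreau, \emph{Proximit\'e et dualit\'e dans un espace hilbertien}, Bull. Soc. Math. France \textbf{93} (1965), 273--299.

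\bibitem{OpenAI} OpenAI, \emph{The Mahler conjecture for general convex bodies}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Pisier} G.~Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, in: Probability and Analysis, Lecture Notes in Math. \textbf{1206}, Springer, 1986, 167--241.

\bibitem{SchrammIll} O.~Schramm, \emph{Illuminating sets of constant width}, Mathematika \textbf{35} (1988), 180--189.

\bibitem{SchrammVol} O.~Schramm, \emph{On the volume of sets having constant width}, Israel J. Math. \textbf{63} (1988), 178--182.

\end{thebibliography}

\end{document}
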